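\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\BB}{\mathbb B}
\newcommand{\m}{\mathfrak m}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\Crss}{\mathcal C_{\mathrm{rss}}}
\newcommand{\Poly}{\operatorname{Poly}(\mathcal C)}
\newcommand{\Mf}{M_{\mathrm{fin}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\Lim}{Lim}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}

\title{Primeness and Tensor Decompositions of II$_1$ Factors Associated With Poly-Acylindrically Hyperbolic Groups}
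\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $L(G)$ is prime for every icc acylindrically hyperbolic group $G$, as conjectured by Chifan, Kida and Pant. The group measure space factors of $G$ are prime as well. We then consider icc groups $\Gamma$ built by finitely many extensions from acylindrically hyperbolic groups, finite groups and groups in the class $\Crss$, and show that every tensor decomposition of $L(\Gamma)$ comes from a direct product decomposition of $\Gamma$. This extends the theorem of de Santiago and Pant on poly-$\Crss$ groups. The acylindrically hyperbolic groups need not be exact or weakly amenable.
\end{abstract}

\maketitle

\section{Introduction}

A II$_1$ factor is \emph{prime} if it is not a tensor product of two II$_1$ factors. Popa's first examples \cite{Po83} were nonseparable, and Ge \cite{Ge98} used free entropy to add the free group factors. Ozawa's solidity theorem \cite{Oz04} covered all icc hyperbolic groups and led to the unique prime factorization results of Ozawa and Popa \cite{OP04}. Deformation/rigidity theory supplied further classes, among them groups with positive first $\ell^2$-Betti number \cite{Pe09} and many amalgamated free products \cite{CH10}.

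Chifan, Kida and Pant \cite{CKP16} treated surface braid groups, mapping class groups in genus at most two, and certain relatively hyperbolic groups. They conjectured that primeness holds for all acylindrically hyperbolic groups \cite[Conjecture 8.2]{CKP16}. The closest recent result we know is due to Chifan, Toyosawa and Yang \cite{CTY26}. They prove primeness for finitely generated groups that are hyperbolic relative to exact subgroups, and they record the general conjecture as open.

\subsection{Statement of the main results}

When $L(\Gamma)$ is not prime, one can ask whether $\Gamma$ accounts for all of its tensor decompositions. Drimbe, Hoff and Ioana \cite{DHI19} showed that it does when $\Gamma$ is measure equivalent to a product of hyperbolic groups. The same conclusion was reached in \cite{CdSS18} for extensions of many amalgamated free products. De Santiago and Pant \cite{dSP18} obtained it for the class $\Quot(\Crss)$ of iterated extensions of groups in $\Crss$. Here $\Crss$ consists of the groups satisfying the normalizer dichotomy of Popa and Vaes \cite{PV14}, which we recall in Section \ref{sec:ext}. That dichotomy is not available for acylindrically hyperbolic groups in general.

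Let $\mathcal C$ be the class of countable groups that are finite, acylindrically hyperbolic, or in $\Crss$. We write $\Gamma\in\Poly$ if there is a subnormal series
\[
1=N_0\triangleleft N_1\triangleleft\cdots\triangleleft N_n=\Gamma
\quad\text{with}\quad N_i/N_{i-1}\in\mathcal C .
\]
This class contains $\Quot(\Crss)$.

\begin{main}\label{A}
Let $\Gamma\in\Poly$ be icc, and suppose $L(\Gamma)=P_1\ot P_2$ for II$_1$ factors $P_1,P_2$. Then there are a decomposition $\Gamma=\Gamma_1\times\Gamma_2$, a scalar $t>0$, an identification $L(\Gamma)=P_1^t\ot P_2^{1/t}$ and a unitary $u\in L(\Gamma)$ such that
\[
P_1^t=uL(\Gamma_1)u^*\qquad\text{and}\qquad P_2^{1/t}=uL(\Gamma_2)u^* .
\]
\end{main}

For $\Gamma\in\Quot(\Crss)$ this is the decomposition in the main theorem of \cite{dSP18}. The additivity of lengths also stated there is a fact about the groups alone, and we do not revisit it.

Theorem \ref{A} follows from a version for finite index subfactors. Given II$_1$ subfactors $P,A$ of corners of $M$, we write $P\approx A$ if $L^2(M)$ contains a nonzero $P$--$A$ subbimodule of finite dimension on both sides.

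\begin{main}\label{B}
Let $\Gamma\in\Poly$ be icc. Let $P,Q$ be commuting II$_1$ subfactors of a corner $qL(\Gamma)q$ that generate a subfactor of finite index. Then $\Gamma$ has a finite index subgroup $\Gamma_1\times\Gamma_2$, with both $\Gamma_i$ icc, such that $P\approx L(\Gamma_1)$ and $Q\approx L(\Gamma_2)$.
\end{main}

The case of a single acylindrically hyperbolic group is already new. We prove it with coefficients.

\begin{main}\label{C}
Let $G$ be a countable acylindrically hyperbolic group, and let $M=B\rtimes G$ be a II$_1$ factor that is a cocycle crossed product of a type I algebra $B$. Then no corner of $M$ contains two commuting diffuse subalgebras generating a subalgebra of finite index. In particular:
\begin{enumerate}
\item $L(G)$ is prime whenever $G$ is icc;
\item $L^\infty(X)\rtimes G$ is prime for every free ergodic p.m.p.\ action $G\curvearrowright X$.
\end{enumerate}
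\end{main}

This settles the conjecture of \cite{CKP16}. It applies to the mapping class groups of closed surfaces of every genus $g\ge3$, to $\operatorname{Out}(\mathbb F_n)$ for $n\ge3$, and to the infinite normal subgroups of these groups. We also obtain unique prime factorization.

\begin{maincor}\label{D}
Every nontrivial icc group $\Gamma\in\Poly$ is a finite product $\Gamma_1\times\cdots\times\Gamma_k$ with each $L(\Gamma_i)$ prime. Up to unitary conjugacy and amplification, every decomposition of $L(\Gamma)$ into two II$_1$ factors comes from a partition of $\{1,\dots,k\}$.
\end{maincor}

\subsection{Comments on the Proof}

Let $P\vee Q\subset M=B\rtimes G$ have finite index, with $P\not\prec B$. The group $G$ carries the projections of \cite{BBF15,BBFS19} onto the cosets of an infinite cyclic subgroup $\langle h\rangle$. We run a random walk on the unitary group of $P$ and record the projections of its Fourier support.

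Suppose first that these projections stay bounded in probability. A product of an element of $P$ and an element of $Q$ then behaves in the same way, but this says nothing directly about linear combinations of such products. We pass to linear combinations using the double ergodicity theorem of Das and Peterson \cite{DP22}, a noncommutative form of a theorem of Kaimanovich \cite{Ka03}. A trilinear estimate then shows that $u_{h^n}$ is asymptotically orthogonal to $P\vee Q$, contradicting finite index. This is the main new step.

So part of the walk reaches a boundary on which $G$ acts amenably, and we deduce that $Q$ is amenable relative to $B$. Central states are used here in the spirit of \cite{BC15,BIP21}. We average in a commutant, as Zimmer does in \cite{Zi78}, and this makes exactness unnecessary. Theorem \ref{C} follows.

When $M$ is full, a spectral gap argument in the style of Popa \cite{Po08} improves relative amenability to $Q\prec B$. See \cite{IM22} for related uses of fullness. The induction along the subnormal series follows the plan of \cite{CKP16,CdSS16,dSP18}.

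\section{Preliminaries}

Groups are countable and tracial von Neumann algebras have separable predual. For $y\in M$, we let $R_y$ denote right multiplication by $y$ on $L^2(M)$, and we write $R(M)=JMJ$. For $\Sigma\le\Gamma$, the \emph{virtual centralizer} $\mathcal V_\Gamma(\Sigma)$ is the group of elements of $\Gamma$ that commute with a finite index subgroup of $\Sigma$. One has $L(\Sigma)'\cap L(\Gamma)\subset L(\mathcal V_\Gamma(\Sigma))$.

The notation $M=B\rtimes G$ always denotes a tracial cocycle crossed product, with canonical unitaries $u_g$. For instance, $L(\Gamma)=L(N)\rtimes(\Gamma/N)$ when $N\triangleleft\Gamma$. For $E\subset G$, let $\chi_E$ be the projection of $L^2(M)$ onto $\bigoplus_{g\in E}L^2(B)u_g$, and put $\chi_g=\chi_{\{g\}}$. This represents $\ell^\infty(G)$ on $L^2(M)$. The span of the spaces $Bu_g$ is a dense $*$-subalgebra $\Mf$. We define $\Delta:M\to M\ot L(G)$ by $\Delta(bu_g)=bu_g\otimes v_g$, where the $v_g$ are the canonical unitaries of $L(G)$.

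\subsection{Inclusions of Algebras}

A subalgebra $A\subset M$ is \emph{amenable relative to} $B$ if $\langle M,e_B\rangle$ has an $A$-central state that restricts to $\tau$ on $M$ \cite{OP10}. If $M=B\rtimes G$ is a factor and some finite index subfactor is amenable relative to $B$, then so is $M$ \cite[Proposition 2.4]{OP10}, and $G$ is amenable.

We use the following facts from \cite{PP86}. A subalgebra $A$ of a II$_1$ factor $M$ has finite index if $\|E_A(x)\|_2\ge\lambda\|x\|_2$ for some $\lambda>0$ and all $x\ge0$. Then $A'\cap M$ is finite dimensional. If $A$ is also a factor, then:
\begin{itemize}
\item $x\le[M:A]E_A(x)$ for $x\ge0$;
\item there are $m_1,\dots,m_k\in M$ with $\|x\|_2^2=\sum_i\|E_A(m_i^*x)\|_2^2$ for all $x\in M$;
\item $A$ is full if $M$ is full.
\end{itemize}

A \emph{virtual splitting} of a II$_1$ factor $M$ is a pair $(P,Q)$ of commuting II$_1$ subfactors of a corner $qMq$ with $[qMq:P\vee Q]<\infty$. It is \emph{normalized} if $q=1$ and $(P\vee Q)'\cap M=\C$. Every virtual splitting gives a normalized one. To see this, cut by a minimal projection of $(P\vee Q)'\cap qMq$, cut by a projection of $P$ so that the unit has trace $1/k$, and tensor $P$ with $M_k(\C)$.

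\begin{lemma}\label{gap}
Let $(P,Q)$ be a normalized virtual splitting of a full II$_1$ factor $M$. There are a finite set $F\subset\U(Q)$ and $\kappa>0$ such that
\[
\sup_{b\in\U(Q)}\|b\xi-\xi b\|\le\kappa\max_{b\in F}\|b\xi-\xi b\|
\qquad\text{for all }\xi\in L^2(M)\otimes\ell^2 .
\]
\end{lemma}

\begin{proof}
It suffices to show that $L^2(M)\ominus L^2(Q'\cap M)$ contains no sequence of almost $Q$-central unit vectors. Suppose $(\xi_n)$ is such a sequence. Put $M_0=P\vee Q=P\ot Q$ and $C=[M:M_0]$. Since $M_0$ is full, so is $Q$. Connes' spectral gap theorem \cite[Theorem 2.1]{Co76} gives a finite set $F_0\subset\U(Q)$ and $\kappa_0>0$ with
\begin{equation}\label{connes}
\|x-E_P(x)\|_2^2\le\kappa_0\sum_{b\in F_0}\|[b,x]\|_2^2\qquad(x\in M_0).
\end{equation}
The same theorem and the Powers--St\o rmer inequality give $\|E_Q(\xi_n\xi_n^*)-1\|_1\to0$.

Let $r_n=E_{P'\cap M}(\xi_n\xi_n^*)$. Then $r_n\le CE_{M_0}(r_n)=CE_Q(\xi_n\xi_n^*)$. Choose finite convex combinations $s_n=\sum_ic_{n,i}w_{n,i}\xi_n\xi_n^*w_{n,i}^*$, with $w_{n,i}\in\U(P)$, such that $\|s_n-r_n\|_1\to0$. The spectral projections $z_n=1_{[0,2C]}(s_n)$ satisfy $\tau(s_n(1-z_n))\to0$. Hence the elements $x_{n,i}=c_{n,i}^{1/2}z_nw_{n,i}\xi_n\in M$ satisfy $\sum_ix_{n,i}x_{n,i}^*\le2C$ and
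\[
\sum_i\|x_{n,i}\|_2^2\to1,\qquad
\sum_i\|[b,x_{n,i}]\|_2^2\to0\ \ (b\in Q),\qquad
\sum_i\|E_{Q'\cap M}(x_{n,i})\|_2^2\to0 .
\]

For fixed $y\in M$ we have $\sum_i\|E_P(yx_{n,i})\|_2^2\to0$. Indeed, by the second limit we may replace $y$ with any convex combination of its $\U(Q)$-conjugates. By the bound $2C$ we may then replace it with $E_{Q'\cap M}(y)$, and the third limit applies.

Put $T_n=\sum_ix_{n,i}e_{M_0}x_{n,i}^*\in\langle M,e_{M_0}\rangle$, where $\Tr(1)=C$. Then $\Tr(T_n)\to1$ and
\[
\Tr(T_nT_m)=\sum_{i,j}\|E_{M_0}(x_{n,i}^*x_{m,j})\|_2^2\le2C .
\]
For $b\in F_0$, the sum $\sum_{i,j}\|[b,x_{n,i}^*x_{m,j}]\|_2^2$ tends to $0$ as $n,m\to\infty$. By \eqref{connes} and the previous paragraph, $\lim_n\limsup_m\Tr(T_nT_m)=0$. So for every $k$ there is a sum $T$ of $k$ of the $T_n$ with $\Tr(T)\ge k/2$ and $\Tr(T^2)\le2Ck+1$. For large $k$ this contradicts $\Tr(T)^2\le C\Tr(T^2)$.
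\end{proof}

\section{Popa's intertwining techniques}

For subalgebras $P,A$ of corners of $M$, the following are equivalent \cite{Po06}, and we then write $P\prec A$.
\begin{enumerate}
\item There are projections $p\in P$ and $r\in A$, a normal unital $*$-homomorphism $\alpha:pPp\to rAr$ and a nonzero partial isometry $v\in rMp$ with $\alpha(x)v=vx$ for $x\in pPp$.
\item No sequence $a_n\in\U(P)$ satisfies $\|E_A(xa_ny)\|_2\to0$ for all $x,y\in M$.
\end{enumerate}
For unital subalgebras, these conditions hold exactly when $L^2(\langle M,e_A\rangle)$ has a nonzero $P$-central vector. If $P\not\prec A_i$ for countably many $A_i$, a single sequence in (2) witnesses this for all $i$ \cite[proof of Theorem 4.3]{IPP08}. If $P\not\prec A$, then $P$ has an abelian subalgebra with the same property \cite[Corollary F.14]{BO08}.

Normalizing a virtual splitting loses nothing: if one of the two new factors intertwines into $A$, so does the corresponding original factor. The next lemma is a case of \cite[Lemma 2.5]{Va13}.

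\begin{lemma}\label{uniform}
Let $(P,Q)$ be a normalized virtual splitting of $M=B\rtimes G$, and suppose $P\prec B\rtimes\Sigma$ for a subgroup $\Sigma\le G$. For each $\varepsilon>0$ there is a finite set $F\subset G$ with $\|a-\chi_{F\Sigma F}a\|_2\le\varepsilon$ for all $a\in\U(P)$.
\end{lemma}

\begin{proof}
Consider the vectors $\xi$ for which $\U(P)\xi$ admits such uniform approximations. They form a closed right $\Mf$-module, hence a space $zL^2(M)$ for some projection $z\in M$. This space contains the element $v^*$ from (1), and it is invariant under $P$. It is also invariant under $b\in Q$: for bounded $\xi$, write $ab\xi=ba\xi$ and approximate $b$ in $\|\cdot\|_2$ by elements of $\Mf$. Thus $z=1$.
\end{proof}

The following is essentially \cite[Proposition 2.4]{CKP16}.

\begin{lemma}\label{descend}
Let $(P,Q)$ be a virtual splitting of $M$, and let $A\subset M$ be a subfactor with $P\prec A$. There are projections $p\in P$ and $r\in A$, an isomorphism $\alpha$ of $pPp$ onto a subfactor $P_1\subset rAr$, and $v\in rMp$ with $\alpha(x)v=vx$, such that:
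\begin{enumerate}
\item $Q_1=P_1'\cap rAr$ is a factor and $[rAr:P_1\vee Q_1]<\infty$;
\item $E_A(vv^*)$ has support $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\alpha$ and $v$ from Popa's theorem. Put $D=P_1'\cap rMr$ and $f=vv^*\in D$. Conjugating by $v$ shows that $f(P_1\vee D)f$ has finite index in $fMf$. So there is $\lambda>0$ with $\lambda\|fyf\|_2\le\|E_{P_1\vee D}(y)\|_2$ for all positive $y\in rMr$.

Since $E_A(D)=Q_1$, we have $E_{P_1\vee D}=E_{P_1\vee Q_1}$ on $rAr$. Let $k=E_A(f)\in Q_1$. For positive $y\in rAr$ we have $kyk\le E_A(fyf)$, and therefore $\lambda\|kyk\|_2\le\|E_{P_1\vee Q_1}(y)\|_2$. Cutting by a spectral projection on which $k$ is invertible gives finite index. Finally, cut by a minimal central projection of the new $Q_1$.
\end{proof}

The relation $P\approx A$ implies both $P\prec A$ and $A\prec P$. It is unchanged when either factor is replaced by a corner or by a finite index extension in $M$. The next lemma is close to arguments in \cite{CdSS16,CdSS18}.

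\begin{lemma}\label{commutant}
Let $(P,Q)$ be a virtual splitting of $M$, and let $A\subset M$ be a II$_1$ subfactor with $P\approx A$. Put $A^c=A'\cap M$. Then $M\prec A\vee A^c$. If $A^c$ is a factor, then $Q\approx A^c$.
\end{lemma}

\begin{proof}
A bimodule witnessing $P\approx A$ yields projections $e\in A$ and $p\in P$, an isomorphism $\alpha$ of $eAe$ onto a finite index subfactor $P_0\subset pPp$, and a nonzero partial isometry $w\in pMe$ with $\alpha(x)w=wx$. Put $D=P_0'\cap pMp\supset Qp$. Then $ww^*\in D$ and $f=w^*w\in A^ce$. Moreover,
\[
w^*Dw=fA^cf,\qquad w^*(P_0\vee D)w=f(A\vee A^c)f .
\]
Since $P_0\vee Qp$ has finite index in $pMp$, the algebra $f(A\vee A^c)f$ has finite index in $fMf$. This gives the first assertion.

The inclusion $P_0\ot Qp\subset P_0\ot D$ has finite index, so $L^2(D)$ has finite dimension over $Q$. If $A^c$ is a factor, so is $ww^*Dww^*$. The closure of $Dw$ is then a $Q$--$fA^cf$ bimodule of finite dimension on both sides, and hence $Q\approx A^c$.
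\end{proof}

\section{Finite Step Extensions of Groups}\label{sec:ext}

A nonamenable group $G$ belongs to $\Crss$ \cite{CIK15} if it satisfies the following dichotomy for every trace preserving action $G\curvearrowright N$. Whenever a subalgebra $A\subset p(N\rtimes G)p$ is amenable relative to $N$, either $A\prec N$ or the normalizer of $A$ generates an algebra that is amenable relative to $N$. Exactness is often included in the definition, but we will not use it.

\begin{lemma}\label{rss}
Let $G\in\Crss$, and let $M=B\rtimes G$ be a II$_1$ factor.
\begin{enumerate}
\item If $A\subset M$ is abelian and $A\not\prec B$, then $A'\cap M$ is amenable relative to $B$.
\item If $(P,Q)$ is a virtual splitting of $M$, then $P\prec B$ or $Q\prec B$.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow \cite{CKP16,dSP18}. For $A\subset M$, the relation $\Delta(A)\prec M\otimes1$ implies $A\prec B$. Likewise, amenability of $\Delta(A)$ relative to $M\otimes1$ implies amenability of $A$ relative to $B$ \cite[Section 3]{CIK15}. So (1) follows from the dichotomy for the trivial action of $G$ on $M$.

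For (2), normalize the splitting and suppose $P\not\prec B$. Choose an abelian $A\subset P$ with $A\not\prec B$. Then $\Delta(Q)$ is amenable relative to $M\otimes1$. Applying the dichotomy to $\Delta(Q)$, we find that $Q\prec B$ or that $P\vee Q$ is amenable relative to $B$. The latter would make $G$ amenable.
\end{proof}

An acylindrically hyperbolic group $G$ has a maximal finite normal subgroup $K(G)$. The quotient $G/K(G)$ is acylindrically hyperbolic \cite[Lemma 5.10]{Hu16}, and it is icc and not inner amenable \cite[Theorem 8.14]{DGO17}. By inserting finite steps, we may therefore assume that the acylindrically hyperbolic quotients in a series for $\Gamma\in\Poly$ are icc. We do so from now on.

\begin{prop}\label{full}
Let $\Gamma\in\Poly$ be icc, with series $(N_i)$. Then every nontrivial $N_i$ is icc and $L(N_i)$ is full.
\end{prop}

\begin{proof}
Amenable normal subgroups of groups in $\mathcal C$ are finite. For acylindrically hyperbolic groups this is \cite[Corollary 1.5]{Os16}, and for $\Crss$ it follows from the definition with $N=\C$. Hence the FC-center of $N_i$ is finite. It is normal in $N_{i+1}$, so it lies in the FC-center of $N_{i+1}$. Downward induction shows that it is trivial.

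We prove fullness by upward induction. Write $M=L(N_i)=B\rtimes G$, where $B=L(N_{i-1})$ is full or equal to $\C$. Suppose $M$ is not full. By \cite[Theorem 3.1]{HU16}, there are decreasing diffuse abelian subalgebras $A_m\subset M$ with $\bigvee_m(A_m'\cap M)=M$. Choose $a_m\in\U(A_m)$ tending weakly to $0$. This is a central sequence.

We claim that $\|\chi_ga_m\|_2\to0$ for each $g\in G$. Otherwise, along a subsequence, the contractions $y_m=\chi_ga_m$ satisfy $\|y_m\|_2\ge\delta>0$. They tend weakly to $0$ and asymptotically commute with $B$. As $l,m\to\infty$, the elements $y_l^*y_m$ and $y_my_m^*$ of $B$ are asymptotically central, hence asymptotically scalar. Therefore
\[
|\tau(y_l^*y_m)|^2=\tau(y_ly_l^*y_my_m^*)+o(1)\ge\delta^4+o(1).
\]
This is impossible, because $\tau(y_l^*y_m)\to0$ for fixed $l$.

The probability measures $g\mapsto\|\chi_ga_m\|_2^2$ are asymptotically invariant under conjugation. By the claim, $G$ is infinite and inner amenable, so $G\in\Crss$. The claim also shows that $A_m\not\prec B$ for every $m$. By Lemma \ref{rss}, each $A_m'\cap M$ is amenable relative to $B$. A limit of the corresponding states is $M$-central, so $G$ is amenable, a contradiction.
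\end{proof}

\section{Acylindrical Hyperbolicity and Projections}\label{sec:geom}

In this section $G$ is an icc acylindrically hyperbolic group. Given an infinite cyclic subgroup $H=\langle h\rangle$, put $\Y=G/H$. We give each coset the metric $|gh^m-gh^n|=|m-n|$, and we identify $H$ with $\Z$. Given maps $\pi_Y:G\to Y$, we write $d_Y(x,y)=|\pi_Y(x)-\pi_Y(y)|$.

\begin{prop}\label{proj}
Let $t\in G\setminus\{1\}$. There are an infinite cyclic subgroup $H=\langle h\rangle$ containing no conjugate of $t$, a constant $\theta>0$, and maps $\pi_Y:G\to Y$ for $Y\in\Y$, with the following properties.
\begin{enumerate}
\item[(G1)] $\pi_{gY}(gx)=g\pi_Y(x)$, and $\pi_Y(x)=x$ for $x\in Y$. The map $\pi_Y$ is constant on every coset $Z\ne Y$; we denote its value by $\pi_Y(Z)$.
\item[(G2)] If $Y\ne Z$ and $d_Y(x,Z)>\theta$, then $\pi_Z(x)=\pi_Z(Y)$.
\item[(G3)] For all $x,y\in G$, the set $\{Y:d_Y(x,y)>\theta\}$ is finite.
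\end{enumerate}
\end{prop}

\begin{proof}
The group $G$ acts acylindrically and non-elementarily on one of its hyperbolic Cayley graphs \cite[Theorem 1.2]{Os16}. Since $K(G)=1$, there are two loxodromic elements, with no nonzero powers conjugate, each of which generates its maximal elementary subgroup \cite[Lemma 5.6]{Hu16}. At most one of the two cyclic subgroups contains a conjugate of $t$. Let $H$ be one that does not.

The nearest point projections between cosets of $H$ satisfy the projection axioms of \cite{BBF15}; see \cite[Theorem H]{BBF15} and \cite[Section 4.5 and Theorem 6.8]{DGO17}. Since $H$ is quasi-isometrically embedded, the axioms also hold for our metric on the cosets. By \cite[Theorem 4.1 and Lemma 4.13]{BBFS19}, these projections can be replaced by equivariant nonempty bounded sets $\pi'_Y(Z)\subset Y$, for $Z\ne Y$, with the following property for some $\theta>0$. Given $X$ and $Z$, only finitely many $Y\ne X,Z$ satisfy $\operatorname{diam}(\pi'_Y(X)\cup\pi'_Y(Z))>\theta$, and for each such $Y$ one has $\pi'_Z(X)=\pi'_Z(Y)$.

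Put $\pi_Y(x)=x$ for $x\in Y$. For $x\notin Y$, let $\pi_Y(x)$ be the least element of $\pi'_Y(xH)$ in the natural order of $Y$. Properties (G1) and (G3) are immediate. Property (G2) is trivial when $x\in Y\cup Z$, and otherwise it follows from the quoted result.
\end{proof}

Put $\ell(g)=\sup_Yd_Y(1,g)$. This function is finite, symmetric and subadditive, and $d_Y(x,xg)\le\ell(g)$ for all $x$ and $Y$. Let $S(x,y)=\{Y:d_Y(x,y)>2\theta\}$. We recall the order on this set from \cite{BBFS19}.

\begin{lemma}\label{order}
For distinct $Y,Z\in S(x,y)$, write $Y<Z$ if $\pi_Y(Z)=\pi_Y(y)$ and $\pi_Z(Y)=\pi_Z(x)$. This defines a total order. The predecessors of $Z$ lie in the finite set $\{Y\ne Z:d_Y(x,Z)>2\theta\}$.
\end{lemma}

\begin{proof}
Either $d_Y(x,Z)>\theta$ or $d_Y(y,Z)>\theta$. In the first case, (G2) gives $\pi_Z(Y)=\pi_Z(x)$. Then $d_Z(y,Y)>\theta$, and (G2) gives $\pi_Y(Z)=\pi_Y(y)$, so $Y<Z$. In the second case $Z<Y$ by symmetry. The two relations exclude each other because $\pi_Y(x)\ne\pi_Y(y)$.

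A cycle $Y<Z<W<Y$ would give $d_Y(W,Z)>\theta$. Then $\pi_Z(y)=\pi_Z(W)=\pi_Z(Y)=\pi_Z(x)$, which is false. The last assertion follows from the definition and (G3).
\end{proof}

\begin{lemma}\label{centralizer}
If no conjugate of $t$ lies in $H$, then $\ell$ is bounded on the centralizer $C_G(t)$.
\end{lemma}

\begin{proof}
Put $c=\ell(t)$, and suppose $x\in C_G(t)$ satisfies $\ell(x)>5c+2\theta$. For every $Y$ we have $d_Y(1,x)=d_{tY}(t,xt)$, so $|d_{tY}(1,x)-d_Y(1,x)|\le2c$.

Let $Y_0$ be the last element of $S(1,x)$ with $d_{Y_0}(1,x)=\ell(x)$, and put $Y_k=t^kY_0$. For $|k|\le2$ we have $d_{Y_k}(1,x)>c+2\theta$. Also $Y_k\ne Y_{k+1}$, since $t$ fixes no coset.

Let $-2\le k\le0$. If $Y_k<Y_{k+1}$, then $\pi_{Y_{k+1}}(Y_{k+2})=t\pi_{Y_k}(x)=\pi_{Y_{k+1}}(xt)$. This point is within $c$ of $\pi_{Y_{k+1}}(x)$, so it differs from $\pi_{Y_{k+1}}(1)$. Hence $Y_{k+1}<Y_{k+2}$. In the same way, $Y_k>Y_{k+1}$ implies $Y_{k+1}>Y_{k+2}$. After replacing $t$ by $t^{-1}$ if necessary, we have $Y_{-1}<Y_0<Y_1<Y_2$. Then
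\[
d_{Y_1}(1,x)=d_{Y_1}(Y_0,Y_2)=d_{Y_0}(Y_{-1},Y_1)=\ell(x),
\]
contrary to the choice of $Y_0$.
\end{proof}

For $\omega$ in the Stone--\v Cech compactification $\beta G$, put $d_Y(x,\omega)=\lim_{k\to\omega}d_Y(x,k)\in[0,\infty]$. When this is finite, $\pi_Y(\omega)=\lim_{k\to\omega}\pi_Y(k)$ exists in $Y$. The Baire set
\[
\Omega=\{\omega\in\beta G:\ \sup\nolimits_Yd_Y(1,\omega)=\infty\}
\]
is invariant under left and right translations.

\begin{lemma}\label{rays}
There are Baire maps $Y_j:\Omega\to\Y$, for $j\ge0$, such that for all $\omega\in\Omega$ and $g\in G$:
\begin{enumerate}
\item $Y_j(\omega g)=Y_j(\omega)$ for all $j$;
\item there is $k\in\Z$ with $gY_j(g^{-1}\omega)=Y_{j+k}(\omega)$ for all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $d_Y(1,\omega)=\infty$ for some $Y$, then $Y$ is unique by (G2). We put $Y_j(\omega)=Y$ for all $j$, and (1) and (2) are clear.

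Otherwise every $\pi_Y(\omega)$ exists. Lemma \ref{order} holds for $S(x,\omega)$, since each step of its proof involves only finitely many cosets. Thus $S(x,\omega)$ is an infinite increasing sequence. Let $Y_j(\omega)$ be the $j$-th term of $S(1,\omega)$. Then $gY_j(g^{-1}\omega)$ is the $j$-th term of $S(g,\omega)$. The sets $\{Y_j=Y\}$ are described by countably many clopen conditions, so they are Baire.

For (1), fix $Y$ and choose $Z\ne Y$ with $d_Z(Y,\omega)>\theta+\ell(g)$. By (G2), $\pi_Y(\omega)=\pi_Y(Z)=\pi_Y(\omega g)$.

For (2), choose $Z$ with $d_Z(1,\omega)>2\theta+\ell(g)$, and let $x\in\{1,g\}$. Then $Z\in S(x,\omega)$. We claim that the terms of $S(x,\omega)$ after $Z$ are exactly the cosets $Y\ne Z$ with $d_Y(Z,\omega)>2\theta$. One inclusion follows from the definition of the order. Conversely, for such a $Y$, (G2) gives $\pi_Z(Y)=\pi_Z(\omega)$ and then $\pi_Y(x)=\pi_Y(Z)$, which proves the claim. Among these terms, $Y<Y'$ is equivalent to $\pi_Y(Y')=\pi_Y(\omega)$. Neither description involves $x$, so the two sequences agree after $Z$.
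\end{proof}

\section{Commuting Subfactors of Crossed Products}\label{sec:core}

Throughout this section, $G$ is icc and acylindrically hyperbolic, and $M=B\rtimes G$ is a II$_1$ factor. We fix a normalized virtual splitting $(P,Q)$ of $M$ with
\[
P\not\prec B,
\]
and we put $M_0=P\vee Q$. We also fix any system of projections as in Proposition \ref{proj}.

Choose a countable subgroup $\cG\subset\U(P)$ generating $P$, a symmetric probability measure $\mu$ on $\cG$ with full support, and a Banach limit $\Lim$. For a bounded function $f$ on $\cG$, put $\m_af(a)=\Lim_n\int f\,d\mu^{*n}$. An operator $T\in\BB(L^2(M))$ is \emph{right harmonic} if $\sum_s\mu(s)R_s^*TR_s=T$, and \emph{left harmonic} if $\sum_s\mu(s)s^*Ts=T$. The formula
\[
\ip{\Phi(T)\xi}{\xi'}=\m_a\ip{T(\xi a)}{\xi'a}
\]
defines a unital completely positive (u.c.p.) map $\Phi$ whose values are right harmonic.

For a finite set $\cY\subset\Y$ and $K>0$, let $\chi(\cY,K)$ be the projection $\chi_E$ associated with $E=\{k\in G:\max_{Y\in\cY}d_Y(1,k)>K\}$. Define
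\[
S_K=\sup_{\cY}\Phi(\chi(\cY,K)),\qquad\varepsilon_K=\ip{S_K1}{1}.
\]
The supremum is taken over an increasing net, so $S_K$ is a right harmonic positive contraction. It decreases as $K$ grows.

\subsection{The Projections Are Unbounded}

The first lemma is the double ergodicity theorem of \cite{DP22}, in the form we need. We include a short martingale proof.

\begin{lemma}\label{double}
If $T$ is left and right harmonic, then its compression to $L^2(M_0)=L^2(P)\otimes L^2(Q)$ has the form $1\otimes T'$.
\end{lemma}

\begin{proof}
Put $D_s=TR_s-R_sT$ for $s\in\cG$. Right harmonicity gives, for every vector $\zeta$,
\[
\sum_s\mu(s)\|D_s\zeta\|^2=\sum_s\mu(s)\|T(\zeta s)\|^2-\|T\zeta\|^2 .
\]
Fix $b\in Q$, and let $f_s(n)=\int\|D_s(wb)\|^2\,d\mu^{*n}(w)$. Since $wbs=wsb$, the identity telescopes to give $\sum_n\sum_s\mu(s)f_s(n)<\infty$.

On the other hand, $D_s$ is left harmonic, so $\|D_s\zeta\|^2\le\sum_a\mu(a)\|D_s(a\zeta)\|^2$. Thus $f_s$ is nondecreasing, and hence zero. It follows that $D_s$ vanishes on $L^2(M_0)$. Exchanging left and right shows that $Ts-sT$ vanishes there too. The compression therefore commutes with both actions of the factor $P$.
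\end{proof}

\begin{lemma}\label{span}
Suppose $\varepsilon_K\to0$ as $K\to\infty$. Then $S_K\to0$ strongly. Moreover, every contraction $x$ in the algebraic tensor product $P\odot Q$ satisfies
\[
\m_a\ip{S_{K+\theta}(ax)}{ax}\le\varepsilon_K .
\]
\end{lemma}

\begin{proof}
We have $d_Y(1,gk)\le\ell(g)+d_{g^{-1}Y}(1,k)$. So for $b\in B$ and $K>\ell(g)$,
\[
\ip{S_K(bu_g)}{bu_g}\le\|b\|^2\varepsilon_{K-\ell(g)} .
\]
This proves the first assertion.

Next we show that $\Phi(\chi_{sHt})=0$ for all $s,t\in G$. Since $P\not\prec B$, the mean ergodic theorem shows that the averages of $ae_Ba^*$ tend to $0$ in $L^2(\langle M,e_B\rangle)$. Hence $\m_a\|E_B(ya)\|_2^2=0$ for all $y\in M$, and so $\Phi(\chi_g)=0$ for all $g$. For each $K$, all but finitely many $k\in sHt$ satisfy $d_{sH}(1,k)>K$. Therefore $\Phi(\chi_{sHt})\le S_K$ for every $K$, and it vanishes.

Now let $b_1,\dots,b_r\in Q$ satisfy $\sum_ib_ib_i^*\le1$. We claim that
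\begin{equation}\label{row}
\sum_i\ip{S_{K+\theta}(\xi b_i)}{\xi b_i}\le\ip{S_K\xi}{\xi}\qquad(\xi\in M).
\end{equation}
Fix $\cY$. By Kaplansky's theorem, choose $y_i\in\Mf$ close to $b_i$ in $\|\cdot\|_2$ with $\sum_iy_iy_i^*\le1$. Let $W$ be the set of $k\in G$ such that $d_Y(k,kg)>\theta$ for some $Y\in\cY$ and some $g$ in the support of some $y_i$. Since $d_Y(k,kg)=d_{k^{-1}Y}(1,g)$, (G3) shows that $W$ is a finite union of sets $sHt$.

If $k\notin W$ and $\max_{\cY}d_Y(1,k)\le K$, then $\max_{\cY}d_Y(1,kg)\le K+\theta$ for all such $g$. The map $\zeta\mapsto(\zeta y_i)_i$ is a contraction, so
\[
\Big(\sum_i\|\chi(\cY,K+\theta)(\zeta y_i)\|^2\Big)^{1/2}
\le\|\chi(\cY,K)\zeta\|+\|\chi_W\zeta\| .
\]
Take $\zeta=\xi a$ with $a\in\cG$. Then $\xi b_ia=\zeta b_i$, which is within $\|\xi\|_\infty\|b_i-y_i\|_2$ of $\zeta y_i$. Average over $a$ and use $\Phi(\chi_W)=0$. Letting $y_i\to b_i$ and taking the supremum over $\cY$ gives \eqref{row}.

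Finally, define $T$ by $\ip{T\xi}{\xi'}=\m_a\ip{S_{K+\theta}(a\xi)}{a\xi'}$. It is left harmonic. It is also right harmonic, because left and right multiplications commute. Write $x=\sum_ia_ib_i$ with $b_i\in Q$ and with $a_i\in P$ orthonormal in $L^2(P)$. Then $\sum_ib_ib_i^*=E_Q(xx^*)\le1$. Lemma \ref{double} and \eqref{row} give
\[
\ip{Tx}{x}=\sum_i\ip{Tb_i}{b_i}
=\m_a\sum_i\ip{S_{K+\theta}(ab_i)}{ab_i}\le\m_a\ip{S_Ka}{a}.
\]
The last quantity equals $\varepsilon_K$, since $S_K$ is right harmonic.
\end{proof}

\begin{prop}\label{unbounded}
We have $\inf_K\varepsilon_K>0$.
\end{prop}

\begin{proof}
Suppose $\varepsilon_K\to0$. Fix contractions $y\in M$ and $x\in P\odot Q$, a positive integer $K$, and an integer $n$ with $n/2>K+2\theta+1$. Put $K'=n/2-K-1$. We will prove that
\begin{equation}\label{key}
|\ip{yu_{h^n}}{x}|\le\varepsilon_K^{1/2}+(2K+1)\ip{S_{K'}y^*}{y^*}^{1/2}+\varepsilon_{n/2-\theta}^{1/2}.
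\end{equation}

Fix $a\in\cG$ and $\delta>0$. Choose a nonzero contraction $c\in\Mf$ with $\|c-ay\|_2\le\delta$. Let $F\subset G$ be its support, and let $\cY=\{gH:g\in F\}$. For $a'\in\cG$, put $\zeta=u_{h^n}a'$ and $z=axa'$. Then $\|z\|_\infty\le1$ and $\ip{yu_{h^n}}{x}=\ip{ay\zeta}{z}$. Let
\[
X=\{k\in G:\ |\pi_H(k)-n|\le K,\ \ d_Y(1,k)\le K\text{ for all }Y\in F^{-1}\cY\setminus\{H\}\},
\]
and put $\zeta_0=\chi_X\zeta$. By (G1), we have $\pi_H(h^nk)=n+\pi_H(k)$, and $d_Y(1,h^nk)=d_{h^{-n}Y}(1,k)$ for $Y\ne H$. Hence $\|\zeta-\zeta_0\|_2\le\|\chi(\cY',K)a'\|_2$, where $\cY'=h^{-n}F^{-1}\cY$. Therefore
\begin{equation}\label{e0}
|\ip{yu_{h^n}}{x}|\le\delta+\|\chi(\cY',K)a'\|_2+|\ip{c\zeta_0}{z}| .
\end{equation}

Expand $c\zeta_0=\sum_{g\in F,\,k\in X}(\chi_gc)(\chi_k\zeta)$, and note that
\[
d_{gH}(1,gk)=|\pi_H(g^{-1})-\pi_H(k)| .
\]
Write $c\zeta_0=\xi_1+\xi_2$, where $\xi_1$ collects the terms for which this number exceeds $n/2$.

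\emph{Estimate for $\xi_1$.} With $c_Y=\chi_Yc$, we have
\[
\xi_1=\sum_{Y\in\cY}\chi(\{Y\},n/2)(c_Y\zeta_0).
\]
We claim that these summands have disjoint supports. Otherwise there is an element $w=gk=g'k'$, with $g,g'\in F$ and $k,k'\in X$, such that the cosets $Y=gH$ and $Y'=g'H$ are distinct and both $d_Y(1,w)$ and $d_{Y'}(1,w)$ exceed $n/2$. We may assume $Y<Y'$ in $S(1,w)$. Then $\pi_{Y'}(g)=\pi_{Y'}(Y)=\pi_{Y'}(1)$, so
\[
d_{g^{-1}Y'}(1,k)=d_{Y'}(g,w)>n/2>K .
\]
This contradicts $k\in X$, and the claim follows.

Since $\sum_Yc_Y^*c_Y=E_{B\rtimes H}(c^*c)\le1$, we get $\|\xi_1\|_2^2\le\sum_Y\|c_Y\zeta_0\|_2^2\le1$. As $\xi_1$ lies in the range of $\chi(\cY,n/2)$,
\begin{equation}\label{e1}
|\ip{\xi_1}{z}|\le\|\chi(\cY,n/2)(axa')\|_2 .
\end{equation}

\emph{Estimate for $\xi_2$.} We have $\xi_2=\sum_{|j-n|\le K}c^{(j)}\zeta^{(j)}$. Here $\zeta^{(j)}$ is the part of $\zeta_0$ supported on $\pi_H^{-1}(j)$, and $c^{(j)}$ is the part of $c$ supported on $\{g:|\pi_H(g^{-1})-j|\le n/2\}$. Every such $g$ satisfies $d_H(1,g^{-1})>K'$. Since $z$ is a contraction, $|\ip{c^{(j)}\zeta^{(j)}}{z}|\le\|c^{(j)}\|_2\|\zeta^{(j)}\|_2$. Thus
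\begin{equation}\label{e2}
|\ip{\xi_2}{z}|\le(2K+1)\big(\|\chi(\{H\},K')(y^*a^*)\|_2+\delta\big).
\end{equation}

Combine \eqref{e0}, \eqref{e1} and \eqref{e2}. The sets $\cY$ and $\cY'$ do not depend on $a'$. Averaging over $a'$ and then letting $\delta\to0$ gives
\[
|\ip{yu_{h^n}}{x}|\le\varepsilon_K^{1/2}+(2K+1)\|\chi(\{H\},K')(y^*a^*)\|_2+\ip{S_{n/2}(ax)}{ax}^{1/2}.
\]
Now average over $a$. The symmetry of $\mu$ and Lemma \ref{span} give \eqref{key}.

The bound \eqref{key} does not depend on $x$. By Kaplansky's theorem it also bounds $\|E_{M_0}(yu_{h^n})\|_1$. Let $n\to\infty$ and then $K\to\infty$, using that $S_{K'}\to0$ strongly. We obtain $\|E_{M_0}(yu_{h^n})\|_2\to0$ for every $y\in M$. But a Pimsner--Popa basis satisfies $\sum_i\|E_{M_0}(m_i^*u_{h^n})\|_2^2=1$ for all $n$, a contradiction.
\end{proof}

\subsection{Relative Amenability}

\begin{thrm}\label{amenable}
The factor $Q$ is amenable relative to $B$.
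\end{thrm}

\begin{proof}
Let $(\sigma,\cH,\eta)$ be the GNS triple of the state $T\mapsto\ip{\Phi(T)1}{1}$ on $\BB(L^2(M))$. This state is the trace on $M$ and on $R(M)$. Hence both algebras act normally on $\cH_0=\overline{\operatorname{span}}\,\sigma(MR(M))\eta$. Since $Q$ commutes with $\cG$, we have $\sigma(b)\eta=\sigma(R_b)\eta$ for $b\in Q$.

The restriction of $\sigma$ to $\ell^\infty(G)=C(\beta G)$ gives a spectral measure $e(\cdot)$ on the Baire subsets of $\beta G$. It commutes with $\sigma(B)$ and $\sigma(R(B))$. Conjugation by $\sigma(u_g)$ sends $e(X)$ to $e(gX)$, and conjugation by $\sigma(R_{u_g})$ sends it to $e(Xg)$. Put $e=e(\Omega)$. By Proposition \ref{unbounded},
\[
\|e\eta\|^2=\inf_K\varepsilon_K>0 .
\]

Let $\cA$ be the abelian von Neumann algebra, with unit $e$, generated by the projections $e(X)$ for right invariant Baire sets $X\subset\Omega$. It commutes with $\sigma(B)$ and $\sigma(R(\Mf))$, and each $\sigma(u_g)$ normalizes it. The space $\cH_1=\overline{\operatorname{span}}\,\cA\cH_0$ is invariant under $\cA$, $\sigma(\Mf)$ and $\sigma(R(\Mf))$.

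\emph{Step 1: a normal right action on $\cH_1$.} Each $f\in\cA$ defines a map $\cH_0\to\cH_1$ that intertwines the actions of $B$ and $R(\Mf)$. So, as a module over these two algebras, $\cH_1$ is contained in a multiple of $\cH_0$. Since $R(M)$ acts normally on $\cH_0$, the action on $\cH_1$ extends to a representation $\sigma_1$ of $C^*(B,R(M))$ that is normal on $R(M)$. It satisfies
\[
\sigma_1(T)f\xi=f\sigma(T)\xi\qquad(f\in\cA,\ \xi\in\cH_0).
\]
By normality, $\sigma_1(R(M))$ commutes with $\cA$ and with $\sigma(\Mf)$ on $\cH_1$.

\emph{Step 2: averaging.} Use Arveson's theorem to extend $\sigma_1$ to a u.c.p.\ map on $\BB(L^2(M))$. Restrict this extension to
\[
\mathcal D=B'\cap\BB(L^2(M))=J\langle M,e_B\rangle J .
\]
The restriction is $R(M)$-bimodular, and its range commutes with $\sigma(B)$. Average it first under conjugation by the abelian group $\U(\cA)$, and then under conjugation by the powers of $\sigma(u_h)$. The result is an $R(M)$-bimodular u.c.p.\ map $\Theta:\mathcal D\to\BB(\cH_1)$ whose range commutes with $\sigma(B)$, $\cA$ and $\sigma(u_h)$.

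For $Y=gH$, the map $\Theta_Y=\operatorname{Ad}\sigma(u_g)\circ\Theta$ depends only on $Y$, and its range commutes with $\cA$. By Lemma \ref{rays}(1), each projection $e(\{Y_j=Y\})$ lies in $\cA$. So the weak$^*$ Banach limit
\[
\Xi(T)=\Lim_j\sum_{Y\in\Y}e(\{\omega:Y_j(\omega)=Y\})\,\Theta_Y(T)
\]
defines an $R(M)$-bimodular u.c.p.\ map whose range commutes with $\sigma(B)$.

Conjugating $\Xi(T)$ by $\sigma(u_g)$ replaces $Y_j(\omega)$ with $gY_j(g^{-1}\omega)$ in this formula. By Lemma \ref{rays}, $\Omega$ is the union of the countably many right invariant Baire sets
\[
\Omega_{k,l}=\{\omega:\ gY_j(g^{-1}\omega)=Y_{j+k}(\omega)\text{ for all }j\ge l\}.
\]
After multiplication by $e(\Omega_{k,l})$, the two sequences eventually differ by a shift, so their Banach limits agree. Thus the range of $\Xi$ commutes with $\sigma(\Mf)$.

\emph{Step 3: a central state.} Put $\varphi(T)=\ip{\Xi(T)e\eta}{e\eta}$ for $T\in\mathcal D$. The compression of $e\,\Xi(T)e$ to $\cH_0$ commutes with $\sigma(\Mf)$. By normality it commutes with $\sigma(M)$. For $b\in\U(Q)$ we have $\sigma_1(R_b)e\eta=e\sigma(b)\eta$, and therefore $\varphi(R_b^*TR_b)=\varphi(T)$. For positive $y\in M$,
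\[
\varphi(R_y)=\|e\sigma(R_{y^{1/2}})\eta\|^2\le\tau(y).
\]

Conjugating by $J$, we obtain a nonzero $Q$-central positive functional on $\langle M,e_B\rangle$. Its restriction to $M$ is $\tau(k\,\cdot)$ for some $k\in Q'\cap M$ with $0\le k\le1$. Conjugation by $\U(P)$ preserves $Q$-centrality, and $E_{P'\cap M}(k)\in M_0'\cap M=\C$. So a limit of convex combinations of conjugates of this functional is $Q$-central and restricts to $\tau(k)\tau$ on $M$. Dividing by $\tau(k)>0$ finishes the proof.
\end{proof}

\subsection{Intertwining in the Full Case}

\begin{thrm}\label{intertwine}
If $M$ is full, then $Q\prec B$.
\end{thrm}

\begin{proof}
We first show that $P\not\prec B\rtimes C_G(t)$ for every $t\ne1$. Otherwise, choose the projections in Proposition \ref{proj} for this $t$. By Lemma \ref{centralizer}, $\ell$ is bounded on $FC_G(t)F$ for every finite $F$. Lemma \ref{uniform} then gives $\varepsilon_K\to0$, contradicting Proposition \ref{unbounded}. Consequently there are $a_n\in\U(P)$ with $\|\chi_{sC_G(t)}a_n\|_2\to0$ for all $s\in G$ and $t\ne1$.

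Let $\widetilde M=M\ot L(G)$, and let $\mathcal E=\Delta^{-1}\circ E_{\Delta(M)}:\widetilde M\to M$. Thus $\mathcal E(x\otimes v_s)=\chi_sx$. We claim that for all $y_1,y_2\in\widetilde M$,
\begin{equation}\label{generic}
\tau\big(y_1\Delta(a_n)y_2\Delta(a_n)^*\big)-\tau\big(\mathcal E(y_1)a_n\mathcal E(y_2)a_n^*\big)\longrightarrow0 .
\end{equation}
Both terms are bounded by $\|y_1\|_2\|y_2\|_2$, so we may take $y_i=x_i\otimes v_{s_i}$ with $x_i\in Bu_{g_i}$. The first term is then
\[
\sum_{k\in G}\tau\big(x_1(\chi_ka_n)x_2(\chi_{s_1ks_2}a_n)^*\big),
\]
and only those $k$ with $g_1kg_2=s_1ks_2$ contribute. If $(g_1,g_2)=(s_1,s_2)$, the two terms of \eqref{generic} coincide. If not, the second term is zero, and the set of contributing $k$ is empty or a left coset of the centralizer of a nontrivial element. The Cauchy--Schwarz inequality then shows that the first term tends to $0$. This proves \eqref{generic}.

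The map $xe_By\mapsto\Delta(x)(y\otimes1)$ identifies $L^2(\langle M,e_B\rangle)$ with $L^2(\widetilde M)$. We write $b$ for $b\otimes1$. Take $F$ and $\kappa$ from Lemma \ref{gap}. By Theorem \ref{amenable} and the usual convexity argument \cite[proof of Theorem 2.1]{OP10}, there are $\xi\in\widetilde M$ for which $\|\mathcal E(\xi\xi^*)-1\|_1$ and $\max_{b\in F}\|\Delta(b)\xi-\xi b\|_2$ are arbitrarily small. Multiplying $\xi$ on the left by $\Delta(\max(\mathcal E(\xi\xi^*),1)^{-1/2})$, we arrange that
\[
r:=\mathcal E(\xi\xi^*)\le1,\qquad\tau(r)\ge\tfrac9{10},\qquad
\max_{b\in F}\|\Delta(b)\xi-\xi b\|_2<\tfrac1{4\kappa}.
\]

Put $X_n=\xi^*\Delta(a_n)\xi\in L^2(M)\otimes\ell^2(G)$. By \eqref{generic},
\[
\|X_n\|_2^2=\tau(ra_nra_n^*)+o(1)\ge\tfrac45+o(1).
\]
Since $r\le1$, \eqref{generic} also shows that for any $\xi'\in\widetilde M$, the elements $\xi'^*\Delta(a_n)\xi$ and $\xi^*\Delta(a_n)\xi'$ have $2$-norm at most $\|\xi'\|_2+o(1)$. For $b\in\U(Q)$ we have
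\[
bX_n-X_nb=(b\xi^*-\xi^*\Delta(b))\Delta(a_n)\xi+\xi^*\Delta(a_n)(\Delta(b)\xi-\xi b).
\]
So for large $n$, $\max_{b\in F}\|[b,X_n]\|_2\le1/(2\kappa)$. Lemma \ref{gap} then gives $\|[b,X_n]\|_2\le1/2$ for all $b\in\U(Q)$. It follows that for every $b\in\U(Q)$,
\begin{align*}
\tfrac12&\le\limsup_n|\ip{bX_nb^*}{X_n}|
=\limsup_n\big|\tau\big((\xi b\xi^*)\Delta(a_n)(\xi b^*\xi^*)\Delta(a_n)^*\big)\big|\\
&\le\|\mathcal E(\xi b\xi^*)\|_2^2 ,
\end{align*}
where the last step is \eqref{generic} again.

Suppose $Q\not\prec B$, and let $b_j\in\U(Q)$ witness this. For $x,x'\in M$ and $s,s'\in G$,
\[
\mathcal E\big((x\otimes v_s)b_j(x'\otimes v_{s'})\big)=\chi_{ss'}(xb_jx')\to0
\]
in $2$-norm. By approximation, $\|\mathcal E(\xi b_j\xi^*)\|_2\to0$, a contradiction.
\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{C}]
We have $M=(B\rtimes K(G))\rtimes(G/K(G))$, and $B\rtimes K(G)$ is of type I. So we may assume that $G$ is icc.

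Suppose two commuting diffuse subalgebras generate a finite index subalgebra of a corner of $M$. That subalgebra has finite dimensional center. Cutting by a minimal central projection gives a virtual splitting $(P,Q)$, which we normalize.

A II$_1$ factor does not intertwine into a type I algebra. So Theorem \ref{amenable} applies to both $(P,Q)$ and $(Q,P)$, and both factors are amenable relative to the amenable algebra $B$. Hence $P$, $Q$ and $P\vee Q=P\ot Q$ are amenable. By finite index, $G$ is amenable, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We prove in addition that $\mathcal V_\Gamma(\Gamma_1)=\Gamma_2$ and $\mathcal V_\Gamma(\Gamma_2)=\Gamma_1$. The proof is by induction on the length $n$ of the series, and the case $n=0$ is vacuous. Put $N=N_{n-1}$ and $M=L(\Gamma)=L(N)\rtimes(\Gamma/N)$.

By Proposition \ref{full}, $M$ is full. We have $P\prec L(N)$ or $Q\prec L(N)$. This is trivial if $\Gamma/N$ is finite, and otherwise it follows from Lemma \ref{rss} or Theorem \ref{intertwine}. By symmetry, assume $P\prec L(N)$. Then $N$ is nontrivial, and it is icc by Proposition \ref{full}.

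Apply Lemma \ref{descend} with $A=L(N)$ to obtain $P_1$, $Q_1$, $r$ and $v$. If $Q_1$ is finite dimensional, put $\Lambda_1=N$ and $\Lambda_2=1$. Otherwise $(P_1,Q_1)$ is a virtual splitting of $L(N)$, and the induction hypothesis provides $\Lambda_1\times\Lambda_2\le N$. In both cases $\Lambda_1$ is icc, each $\Lambda_i$ is the virtual centralizer in $N$ of the other, and $P_1\approx L(\Lambda_1)$ inside $L(N)$.

Since $E_{L(N)}(vv^*)$ has support $r$, left multiplication by $v^*$ is injective on $r\ell^2(N)$. It therefore carries a bimodule witnessing $P_1\approx L(\Lambda_1)$ to a nonzero bimodule in $L^2(M)$. This shows that $P\approx L(\Lambda_1)$ inside $M$.

Let $\Gamma_2=\mathcal V_\Gamma(\Lambda_1)$. An element $\gamma\in\Gamma_2$ normalizes $N$ and commensurates $\Lambda_1$. So it normalizes $\mathcal V_N(\Lambda_1)=\Lambda_2$, and hence also $\mathcal V_N(\Lambda_2)=\Lambda_1$. It induces an automorphism of the icc group $\Lambda_1$ that is trivial on a finite index subgroup, and such an automorphism is trivial. Thus $\Gamma_2$ commutes with $\Lambda_1$, and $L(\Lambda_1)'\cap M=L(\Gamma_2)$.

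Lemma \ref{commutant} gives $M\prec L(\Lambda_1\Gamma_2)$, so $\Lambda_1\Gamma_2$ has finite index in $\Gamma$. Since $\Gamma$ is icc, so is $\Gamma_2$. The same lemma now gives $Q\approx L(\Gamma_2)$.

Finally, put $\Gamma_1=\mathcal V_\Gamma(\Gamma_2)\supset\Lambda_1$. Since $\Gamma_2$ is icc, we have $\Gamma_1\cap\Gamma_2=1$ and $\Gamma_1\cap\Lambda_1\Gamma_2=\Lambda_1$. Hence $[\Gamma_1:\Lambda_1]<\infty$ and $\mathcal V_\Gamma(\Gamma_1)=\Gamma_2$. The groups $\Gamma_1$ and $\Gamma_2$ normalize each other and meet trivially, so they commute. Their product has finite index, so $\Gamma_1$ is icc, and $P\approx L(\Gamma_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $\Gamma_1,\Gamma_2$ from the preceding proof, applied to $(P_1,P_2)$. Then $L(\Gamma_i)\prec P_i$, and the factors $L(\Gamma_1)$ and $L(\Gamma_2)$ are each other's relative commutants in $M=L(\Gamma)$.

By \cite[Proposition 12]{OP04}, a subfactor that intertwines into $P_1$ and has factorial relative commutant is unitarily conjugate into $P_1^s$, for some decomposition $M=P_1^s\ot P_2^{1/s}$. So $uL(\Gamma_1)u^*\subset P_1^s$ for some unitary $u$. Taking relative commutants gives
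\[
uL(\Gamma_2)u^*=D\ot P_2^{1/s},\qquad\text{where }D=(uL(\Gamma_1)u^*)'\cap P_1^s .
\]
The algebra $D$ is a factor. It is not diffuse, since $L(\Gamma_2)\prec P_2$. Thus $D=M_k(\C)$ for some $k$.

With $t=s/k$ we get $uL(\Gamma_2)u^*=P_2^{1/t}$. Its relative commutant is $uL(\Gamma_1)u^*=P_1^t$. These two algebras generate $M$, so $\Gamma=\Gamma_1\times\Gamma_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
In a group from $\mathcal C$, two commuting subgroups whose product has finite index cannot both be infinite. For acylindrically hyperbolic groups this follows from \cite[Corollary 7.3]{Os16}. For $\Crss$ it follows from two applications of the dichotomy with $N=\C$.

Suppose $k$ pairwise commuting infinite subgroups generate a finite index subgroup of $N_n$. At least $k-1$ of them have finite image in $N_n/N_{n-1}$. It follows that the intersections of the $k$ subgroups with $N_{n-1}$ generate a finite index subgroup of $N_{n-1}$, and that at least $k-1$ of these intersections are infinite. By induction, $k\le n$.

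Hence $\Gamma=\Gamma_1\times\cdots\times\Gamma_k$ with each $\Gamma_i$ nontrivial and directly indecomposable. Since $\Gamma$ has trivial center, every direct factor of $\Gamma$ has the form $\Gamma_I=\prod_{i\in I}\Gamma_i$. Theorem \ref{A} now gives the statement about partitions.

If $L(\Gamma_i)=P\ot Q$ for II$_1$ factors $P$ and $Q$, then $P$ is a tensor factor of $L(\Gamma)$. So $L(\Gamma_I)\prec P\subset L(\Gamma_i)$ for some nonempty $I$. This forces $I=\{i\}$, so $P\ot Q\prec P$. That is impossible because $Q$ is diffuse.
\end{proof}

\section{Closing remarks}

Theorem \ref{C} also describes $L(G)$ when the acylindrically hyperbolic group $G$ is not icc. In that case $L(G)$ is a finite direct sum of amplifications of factors $M_k(\C)\rtimes G_0$, where $G_0$ has finite index in $G/K(G)$. Every summand is therefore prime.

Our argument uses the commuting factor $Q$ in an essential way, both in Lemma \ref{span} and in Theorem \ref{amenable}. It does not show that acylindrically hyperbolic groups belong to $\Crss$, and it gives no information about Cartan subalgebras. Infinite amenable quotients cannot simply be added to $\mathcal C$. Indeed, the group of finitely supported permutations of $\mathbb N$ is directly indecomposable, while its factor is hyperfinite and so is not prime.

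\end{document}
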